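# Randomized Continuation for Forward–Backward Splitting: Local Minimizers of Smoothed Non-convex Problems in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the Forward–Backward method for the sum of a smooth and a non-smooth function, neither of them convex, when the objective carries a small Gaussian linear term. We first run the method along a random walk of objectives that ends at the given one. With high probability, it reaches the basin of a well-conditioned local minimizer in polynomially many iterations, and then converges linearly. This covers losses with Lipschitz gradient and Hessian, combined with penalties such as the $\ell_0$ pseudo-norm, the rank or orthogonality constraints. No Kurdyka–Łojasiewicz, non-degeneracy or strict saddle hypothesis is needed. The same argument finds a locally maximal cut of an arbitrary graph in smoothed polynomial time. We then remove the random walk. Bounded sequences of the multi-step inertial method still converge linearly for almost every perturbation, but the plain method can need exponentially many iterations.

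# 1 Introduction

## 1.1 Smoothed non-convex optimization

Splitting methods are routinely applied to non-convex problems of statistics and machine learning, where they are seen to select a local minimizer and approach it at a linear rate. In the worst case this task is computationally hard. We ask whether it becomes easy after a small random perturbation, in the sense of the smoothed analysis of Spielman and Teng [25].

The problems under study are

$$\min_{x\in\mathbb R^n}\big\{\Phi_v(x)\stackrel{\rm def}{=}R(x)+F(x)-\langle v,x\rangle\big\},\qquad v\sim\mathcal N(0,\sigma^2{\rm Id}),\tag{$\mathcal P_v$}$$

where

(**A.1**) $R:\mathbb R^n\to\mathbb R\cup\{+\infty\}$ is proper, lower semi-continuous (lsc) and bounded from below;

(**A.2**) $F:\mathbb R^n\to\mathbb R$ has an $L$-Lipschitz gradient.

We write $\Phi=R+F$. This function is fixed before $v$ is drawn. An algorithm can evaluate $\nabla F-v$ and the proximity operator of $R$, but it is not told $v$. The following problems are typical.

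**Example 1.1 (Smooth minimization).** Here $R=0$ and $F$ has Lipschitz gradient and Hessian, as in regression with a smooth non-convex loss and a ridge term.

**Example 1.2 (Sparse and low-rank models).** The penalty is $\mu\|x\|_0$, $\mu\,{\rm rank}(x)$, or a sum of such terms over blocks, as in

$$\min_{x=(x_s,x_l)}\tfrac12\|y-x_s-x_l\|^2+\tfrac\alpha2\|x\|^2+\mu_1\|x_s\|_0+\mu_2{\rm rank}(x_l).$$

**Example 1.3 (Orthogonality constraints).** A polynomial is minimized over spheres or matrices with orthonormal columns. It can be cut off away from the constraint set to satisfy (**A.2**).

**(Inertial) Forward–Backward** One Forward–Backward (FB) step for $\Phi_v$ with step-size $\gamma$ is

$$x_{k+1}\in{\rm prox}_{\gamma R}\big(x_k-\gamma\nabla F(x_k)+\gamma v\big).\tag{1.1}$$

The multi-step inertial version (MiFB) of Liang, Fadili and Peyré [20] is

$$\begin{aligned}y_{a,k}&=x_k+\textstyle\sum_{i=0}^{s-1}a_{i,k}(x_{k-i}-x_{k-i-1}),\qquad y_{b,k}=x_k+\sum_{i=0}^{s-1}b_{i,k}(x_{k-i}-x_{k-i-1}),\\ x_{k+1}&\in{\rm prox}_{\gamma R}\big(y_{a,k}-\gamma\nabla F(y_{b,k})+\gamma v\big),\end{aligned}\tag{1.2}$$

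with $x_{-s}=\dots=x_0$. Bounded sequences converge under the Kurdyka–Łojasiewicz (KL) property [5, 20]; see [18] for a recent framework of this type. In [20], finite identification and a local linear rate are derived from partial smoothness, non-degeneracy and restricted injectivity at the limit. These hypotheses concern a point that is unknown in advance, and they do not say when the linear regime starts.

**The worst case** Recognizing a local minimizer is co-NP-hard [22]. Computing a stationary point to an accuracy given in binary is PLS-complete without constraints [17] and CLS-complete with constraints [16]. Perturbed or second-order methods [19, 23] reach approximate second-order points in time polynomial in the inverse accuracy. Faster convergence to a true local minimizer requires further hypotheses on the landscape.

**The perturbed case** For semi-algebraic $\Phi$, almost every $v$ gives non-degenerate local minimizers [14]. Damped proximal methods then avoid saddle points in the weakly convex case [13]. These results are qualitative. Isolation lemmas [21, 7] are quantitative, but they describe the global minimizer, which one cannot compute. They do not apply to the point selected by an algorithm among exponentially many critical points. Polynomial smoothed bounds are known for special structures, *e.g.* [3, 4, 11]. We know of none for general non-convex problems, even with $R=0$.

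## 1.2 Contributions

**Local minimizers in smoothed polynomial time** Algorithm 1 adds noise to the given objective and removes it along a random walk of random length, while taking FB steps. Theorem 2.1 shows that it finds a local minimizer of ($\mathcal P_v$) to accuracy $\epsilon$ in time polynomial in $n$, $1/\sigma$, $\log(1/\epsilon)$ and the regularity constants. The basin, the quadratic growth and the linear rate at this minimizer are all polynomially bounded.

**Discrete local search** The probabilistic part of the proof works for any descent procedure. It gives a smoothed polynomial algorithm for local search problems with Gaussian linear costs, including local Max-Cut on arbitrary graphs (Theorem 2.3).

**Convergence without continuation** For almost every $v$, bounded MiFB sequences converge linearly under (**A.1**)-(**A.2**) alone (Theorem 3.1). The expected number of iterations is polynomial when the non-convexity has bounded rank. For FB it can be exponential on the class of Theorem 2.1 (Theorem 3.3).

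Following a random path of instances is an idea from polynomial system solving [8, 9]. Bounding the response to noise by the range of a potential is familiar from online learning [2]. The point here is that such a bound survives for *local* minimizers chosen adaptively, and can be transferred to a prescribed instance.

---

**Algorithm 1:** Forward–Backward with randomized continuation

---

**Initial**: $x_0\in{\rm dom}(R)$, integers $m,N\geq1$, and $\gamma,\eta>0$.

Draw $J$ uniformly in $\{1,\dots,N\}$ and independent $g_1,\dots,g_J\sim\mathcal N(0,{\rm Id})$. Let

$$v_j=v-\eta\,(g_{j+1}+\dots+g_J),\qquad 0\le j\le J.\tag{1.3}$$

**Phase I**: for $j=1,\dots,J$, obtain $x_j$ from $x_{j-1}$ by a *block* of FB steps for $\Phi_{v_j}$: first $m$ steps of size $\gamma$, then one step of size $2\gamma$.

**Phase II**: from $y_0=x_J$, generate $y_1,y_2,\dots$ by FB steps of size $\gamma$ for $\Phi_v$.

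---

Only the differences $v_j-v$ are needed to run the algorithm.

## 1.3 Notations

We set ${\rm prox}_{\gamma R}(u)={\rm Argmin}_x\,\gamma R(x)+\frac12\|x-u\|^2$. In Algorithm 1, ties are broken by a fixed Borel rule. The closed ball is $\mathbb B(x,r)$. Matrix variables carry the Frobenius norm, and Jacobians the operator norm. For $B\succeq0$ we write $\|x\|_B^2=\langle Bx,x\rangle$. Complexity is counted in FB steps, in exact arithmetic.

# 2 Global convergence with continuation

## 2.1 Polynomial complexity

Fix $\gamma>0$ with $4\gamma L\le1$. We need two further assumptions.

(**A.3**) There is $r>0$ such that:

(a) $\gamma\nabla^2F$ exists and is $1/r$-Lipschitz;

(b) whenever $x\in{\rm prox}_{2\gamma R}(x+2\gamma p)$, the map ${\rm prox}_{\gamma R}$ is single-valued and differentiable on $\mathbb B(x+\gamma p,r)$, with a $1/r$-Lipschitz Jacobian.

(**A.4**) There is $\Delta\in\,]0,+\infty[$ with $\mathbb E\big[\Phi_u(x_0)-\inf\Phi_u\big]\le\Delta$ for $u\sim\mathcal N(0,2\sigma^2{\rm Id})$.

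Condition (**A.3**)(b) involves the penalty only, and is checked for Examples 1.1–1.3 in Section 4. Condition (**A.4**) bounds the initial gap. If ${\rm dom}(R)$ has diameter $D$, one can take $\Delta=\Phi(x_0)-\inf\Phi+\sqrt{2n}\,\sigma D$. If $\Phi\geq\frac\alpha2\|\cdot\|^2$ and $x_0=0$, one can take $\Delta=\Phi(0)+n\sigma^2/\alpha$.

**Theorem 2.1 (Smoothed polynomial complexity).** *Suppose that* (**A.1**)-(**A.4**) *hold, and let $\delta\in\,]0,1/2]$. Run Algorithm 1 with*

$$m=\Big\lceil\frac{10^6\,n}{\delta^3}\Big(1+\frac{\Delta}{\gamma\sigma^2}\Big)\Big\rceil,\qquad N=\Big\lceil\frac{m^6\gamma^2\sigma^2}{r^2}\Big\rceil,\qquad\eta=\frac{\delta\sigma}{\sqrt{nN}}.\tag{2.1}$$

*With probability at least $1-\delta$ over $v$ and the draws of the algorithm, there is a fixed point $x^\star$ of* (1.1) *such that:*

(i) *$x^\star$ is a local minimizer of $\Phi_v$, and*

$$\Phi_v(y)\geq\Phi_v(x^\star)+\frac{\|y-x^\star\|^2}{20\gamma m^2}\qquad\text{for all }y\in\mathbb B\Big(x^\star,\frac r{70m}\Big);$$

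(ii) *$\|y_k-x^\star\|\le r\,\big(1-\frac1{2m}\big)^k$ for all $k\geq0$;*

(iii) *if $R=\mu\|\cdot\|_0$ (resp. $\mu\,{\rm rank}$), every $y_k$ has the support (resp. the rank) of $x^\star$.*

The proof is in Section A.

**Remark 2.2.**

(i) Accuracy $\epsilon<r$ is reached after at most $N(m+1)+\lceil2m\log(r/\epsilon)\rceil$ steps. For $R=0$ and an $M$-Lipschitz Hessian, one may take $\gamma=1/(4L)$ and $r=4L/M$. We have not tried to lower the degree of the polynomial.

(ii) The mechanism is as follows. At a degenerate point or a saddle, a random change of $v$ of size $\eta$ lets the next block gain much more than $\eta^2$. The changes have mean zero, so the expected total gain is at most $\Delta$. Such points can therefore occupy only a small fraction of the walk. Since $J$ is random, the last time behaves like a typical one.

(iii) Condition (**A.3**)(b) fails for the $\ell_1$ norm and for box constraints, whose proximity operators have kinks. For these penalties we obtain a polynomial bound only in the setting of Remark 3.2(ii).

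## 2.2 Discrete local search

Let $X$ be a finite set, $f:X\to\mathbb R$, $\phi:X\to\mathbb Z^d$, and $f_v=f-\langle v,\phi\rangle$ with $v\sim\mathcal N(0,\sigma^2{\rm Id})$ in $\mathbb R^d$. Each $x\in X$ has a set of neighbours $x'$, all with $\phi(x')\neq\phi(x)$. Let $\Delta$ satisfy (**A.4**) with $f_u$ in place of $\Phi_u$. Run Phase I with the following block: *move to a neighbour as long as one of them lowers $f_{v_j}$ by more than $\eta/2$*, choosing among such neighbours by any fixed rule.

**Theorem 2.3 (Exact local optima).** *Let $\delta\in\,]0,1/2]$, $N=\lceil576\,d\Delta^2/(\delta^4\sigma^2)\rceil$ and $\eta=\delta\sigma/\sqrt{dN}$. With probability at least $1-\delta$, at most $N$ moves are made in total, and $f_v(x_J)<f_v(x')$ for every neighbour $x'$ of $x_J$.*

The proof is in Section A.

**Remark 2.4.** Take a graph with $d$ edges and no isolated vertex, with mean weights in $[-1,1]$ and $\sigma\le1$. Let $\phi(x)$ be the indicator of the cut, and let neighbours differ by one vertex. Then $\Delta=3d$ is admissible, so a locally maximal cut is found in $O(d^3\sigma^{-2}\delta^{-4})$ rounds and flips.

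This problem is PLS-complete [24]. The smoothed bounds known to us are polynomial for complete graphs [4] and quasi-polynomial for general graphs [15, 10]. They concern the unmodified FLIP method and allow more general noise. Theorem 2.3 uses a different algorithm and does not settle the complexity of FLIP.

# 3 Convergence without continuation

We now apply the methods directly to $\Phi_v$, and drop (**A.3**)-(**A.4**) for the upper bounds.

## 3.1 Linear convergence of MiFB

For the scheme (1.2), assume

$$\vartheta\stackrel{\rm def}{=}1-\gamma L-2\textstyle\sum_i\omega_i>0,\qquad\text{where }\ \omega_i\stackrel{\rm def}{=}\sup_k\big(|a_{i,k}|+\gamma L|b_{i,k}|\big).\tag{3.1}$$

For constant parameters, this follows from condition (2.3) of [20]. Call a matrix $B\succeq0$ *admissible* if $\Phi+\frac12\|\cdot\|_B^2$ is convex, or if $B=(L+1/\gamma){\rm Id}$.

**Theorem 3.1 (Linear convergence without the KL property).** *Suppose that* (**A.1**), (**A.2**) *and* (3.1) *hold.*

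(i) *For almost every $v$, every bounded MiFB sequence converges R-linearly to a critical point of $\Phi_v$.*

(ii) *Let $K$ be a compact convex set of diameter $D$, let $B$ be admissible, and let $0<\epsilon<D$. There is a random variable $M(v)$ such that every MiFB sequence contained in $K$ has at most $M(v)$ steps longer than $\epsilon$, and, with an absolute constant $C$,*

$$\mathbb E\,M\le C\,\frac{s+1}{\vartheta}\Big(1+\frac{nD}{\gamma\sigma}\Big)\det\Big({\rm Id}+\frac{2D}{\sigma}B\Big)\Big\lceil\log_2\frac{\sqrt{s+1}\,D}{\epsilon}\Big\rceil.\tag{3.2}$$

The proof is in Section B.

**Remark 3.2.**

(i) Without perturbation, gradient descent can fail to converge on $C^\infty$ functions [1]. For convex $\Phi$, the generic non-degeneracy behind (i) is classical and comes from Alexandrov's theorem. The proof of (ii) is a quantitative Sard argument in the spirit of [26].

(ii) The bound (3.2) is polynomial for every convex problem, and more generally when $B$ has bounded rank. This includes quadratic programs with a fixed number of negative eigenvalues.

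## 3.2 An exponential lower bound

**Theorem 3.3 (FB alone is not polynomial).** *Let $n\geq3$, $F=0$, $\gamma=1$, $x_0=0$ and $\sigma=1/(200n)$. There is a semi-algebraic $R$ satisfying* (**A.1**)-(**A.4**) *with $r=1/5$ and $\Delta=O(n)$ such that, with probability at least $1-1/(4n)$, each of the first $2^{n-2}$ steps of* (1.1) *has length at least $2^{-n}/25$.*

The proof is in Section C. In this example, the trajectory reads one coordinate of $v$ by bisection, and then enters a valley whose slope nearly cancels it. Algorithm 1 solves the same instances in polynomial time.

# 4 Examples of admissible penalties

We verify (**A.3**)(b). Below, $c>0$ is an absolute constant. The condition is trivial for $R=0$, and it passes to sums over separate blocks of variables with the smallest of the radii.

We use the following standard estimate. Let $h$ be odd and smooth, with $h''$ compactly supported, and let $h[u]$ be obtained by applying $h$ to the singular values of $u$. Then *the Jacobian of $u\mapsto h[u]$ is Lipschitz, with a constant depending on $h$ only*. Indeed, $h[u]$ is the off-diagonal block of $h(U)$, where $U=\left(\begin{smallmatrix}0&u\\u^\top&0\end{smallmatrix}\right)$. Writing $h''(t)=\int a(\zeta)e^{i\zeta t}d\zeta$ with $a$ integrable, we have

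$$h(U)=h'(0)U+\int a(\zeta)\,\zeta^{-2}\big({\rm Id}+i\zeta U-e^{i\zeta U}\big)d\zeta.$$

By Duhamel's formula, the second derivative of $U\mapsto e^{i\zeta U}$ has norm at most $\zeta^2$.

**Example 4.1 ($\ell_0$ pseudo-norm and rank).** Let $\tau=\sqrt{\gamma\mu}$. The maps ${\rm prox}_{2\gamma R}$ and ${\rm prox}_{\gamma R}$ hard-threshold the entries, or the singular values, at $2\tau$ and $\sqrt2\tau$ respectively. If $x\in{\rm prox}_{2\gamma R}(x+2\gamma p)$, the absolute entries (singular values) of $x+\gamma p$ thus avoid $]\tau,2\tau[$. On $\mathbb B(x+\gamma p,\tau/5)$ they avoid $]1.2\tau,1.8\tau[$.

On this ball, ${\rm prox}_{\gamma R}$ is linear in the $\ell_0$ case. In the rank case it equals $\tau h[\cdot/\tau]$, where $h(t)=0$ on $[0,1.2]$ and $h(t)=t$ for $t\geq1.8$. Hence $r=c\sqrt{\gamma\mu}$ works.

**Example 4.2 (Orthogonality).** Let $R$ be the indicator of $\{x:x^\top x={\rm Id}\}$. If $x$ is a projection of $x+2\gamma p$, then $x+2\gamma p=xS$ with $S\succeq0$. So $x+\gamma p=x({\rm Id}+S)/2$ has singular values at least $1/2$. Within distance $1/4$ of this point, the projection is $h[\cdot]$ with $h(t)=1$ for $t\geq1/4$. Hence $r=c$ works.

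# A Proof of Theorems 2.1 and 2.3

## A.1 The last time is typical

Let $X$ be a Borel subset of a Euclidean space, and let $f:X\to\mathbb R$ and $\phi:X\to\mathbb R^d$ be Borel. Put $f_w=f-\langle w,\phi\rangle$. Let $\mathcal D:X\times\mathbb R^d\to X$ be a Borel map such that

$${\rm gain}(x,w)\stackrel{\rm def}{=}f_w(x)-f_w\big(\mathcal D(x,w)\big)\geq0.$$

**Lemma A.1.** *Assume that $\mathbb E[f_u(x_0)-\inf f_u]\le\Delta$ for $u\sim\mathcal N(0,2\sigma^2{\rm Id})$. Let $\delta\le1/2$, $\eta=\delta\sigma/\sqrt{dN}$ and $\theta\geq12\Delta/(\delta N)$. Let $v\sim\mathcal N(0,\sigma^2{\rm Id})$, define $v_j$ by* (1.3), *and let $x_j=\mathcal D(x_{j-1},v_j)$. With probability at least $1-\delta$:*

(a) *${\rm gain}(x_{J-1},v_J)\le\theta$;*

(b) *$\mathbb P_g\big({\rm gain}(x_J,v_J+\eta g)>\theta\big)\le1/4$, where only the fresh vector $g\sim\mathcal N(0,{\rm Id})$ is random;*

(c) *$\sum_{j\le J}{\rm gain}(x_{j-1},v_j)\le N\theta$.*

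**Proof.** We first consider a walk that *starts* from the Gaussian law. Let $w_0\sim\mathcal N(0,\sigma^2{\rm Id})$ and $w_j=w_{j-1}+\eta g_j$ for $1\le j\le N+1$, with $w_0$, $J$ and the $g_j$ independent. Set

$$x_j=\mathcal D(x_{j-1},w_j),\qquad G_j={\rm gain}(x_{j-1},w_j),\qquad Y_j=f_{w_{N+1}}(x_j)-\inf f_{w_{N+1}}\geq0.$$

The points $x_{j-1}$ and $x_j$ are determined by $w_0,\dots,w_j$. Moreover, $f_w(x)$ is affine in $w$, and $w_{N+1}-w_j$ is centred and independent of the past. Therefore

$$\mathbb E[Y_{j-1}\mid w_0,\dots,w_j]=\mathbb E[Y_j\mid w_0,\dots,w_j]+G_j.$$

The function $u\mapsto f_u(x_0)-\inf f_u$ is convex, and $w_{N+1}$ has variance $\sigma^2+(N+1)\eta^2\le2\sigma^2$ per coordinate. Jensen's inequality gives $\mathbb EY_0\le\Delta$, whence

$$\textstyle\sum_{j=1}^{N+1}\mathbb E\,G_j\le\Delta.\tag{A.1}$$

Since $J$ is uniform and independent of the walk, Markov's inequality shows that each of the events $G_J>\theta$, $G_{J+1}>\theta$ and $\sum_jG_j>N\theta$ has probability at most $\Delta/(N\theta)$. The probability in (b) is that of $G_{J+1}>\theta$ given $J$ and $w_0,\dots,w_J$. So (b) fails with probability at most $4\Delta/(N\theta)$. For this walk, (a)–(c) thus hold outside an event of probability $6\Delta/(N\theta)\le\delta/2$.

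It remains to compare $(w_0,\dots,w_J)$ with $(v_0,\dots,v_J)$. Their lengths and increments have the same joint law. Condition on these, and let $S=\eta(g_1+\dots+g_J)$. Then $w_0\sim\mathcal N(0,\sigma^2{\rm Id})$, whereas $v_0\sim\mathcal N(-S,\sigma^2{\rm Id})$. These laws are within $\|S\|/(\sqrt{2\pi}\sigma)$ in total variation, and $\mathbb E\|S\|\le\eta\sqrt{dN}=\delta\sigma$. The laws of the two paths are therefore within $\delta/2$. Properties (a)–(c) depend only on the path, and the lemma follows. □

**Proof of Theorem 2.3.** Apply Lemma A.1 with $\theta=\eta/2$, which is allowed by the choice of $N$. Every move gains more than $\theta$, so (c) bounds the number of moves by $N$.

Suppose that a neighbour $x'$ of $x_J$ has $f_v(x')\le f_v(x_J)$. Then

$$f_{v+\eta g}(x_J)-f_{v+\eta g}(x')\geq\eta\langle g,\phi(x')-\phi(x_J)\rangle.$$

As $\|\phi(x')-\phi(x_J)\|\geq1$, the right-hand side exceeds $\eta/2$ with probability more than $0.3$. In that case the block makes a move and gains more than $\theta$. This contradicts (b). □

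## A.2 Small gains imply contraction

**Lemma A.2.** *Let $4\gamma L\le1$.*

(i) *An FB step with displacement $d$ lowers the objective by at least $\frac3{8\gamma}\|d\|^2$ for step-size $\gamma$, and by at least $\frac1{8\gamma}\|d\|^2$ for step-size $2\gamma$.*

(ii) *If $x\in{\rm prox}_{2\gamma R}(x+2\gamma p)$ and $y\in{\rm prox}_{\gamma R}(x+\gamma p+h)$, then $\|y-x\|\le4\|h\|$.*

**Proof.** For step-size $\gamma'$, the definition of the proximity operator and (**A.2**) give a decrease of $\frac12(1/\gamma'-L)\|d\|^2$. This proves (i). In (ii), the two inclusions give

$$\langle\gamma p,y-x\rangle-\tfrac14\|y-x\|^2\le\gamma R(y)-\gamma R(x)\le\langle\gamma p+h,y-x\rangle-\tfrac12\|y-x\|^2.$$

Hence $\frac14\|y-x\|^2\le\langle h,y-x\rangle$. □

Take $X={\rm dom}(R)$, $f=\Phi$, $\phi(x)=x$, and let $\mathcal D$ be one block of Algorithm 1. Define

$$t=\gamma\eta,\qquad\theta=2^{-14}\,mt^2/\gamma.$$

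By (2.1), we have $t\le r/m^3$, $m\geq10^6n$ and $\theta\geq12\Delta/(\delta N)$. So Lemma A.1 applies. From now on we fix an outcome for which (a) and (b) hold, and write $x=x_J$. By Lemma A.2(i), the displacements in any block of gain at most $\theta$ satisfy

$$\textstyle\sum_i\|d_i\|^2\le2^{-11}mt^2.\tag{A.2}$$

**Linearization** Let $x^-$ be the iterate that precedes $x$ in the last block. Then $x\in{\rm prox}_{2\gamma R}(x+2\gamma p)$, where

$$p=v-\nabla F(x^-)+(x^--x)/(2\gamma).$$

Put $\bar u=x+\gamma p$, and let $\Pi$ be the restriction of ${\rm prox}_{\gamma R}$ to $\mathbb B(\bar u,r)$. Define

$$P=\nabla\Pi(\bar u),\qquad G={\rm Id}-\gamma\nabla^2F(x),\qquad U(y,w)=y-\gamma\nabla F(y)+\gamma w.$$

Lemma A.2(ii) gives $\Pi(\bar u)=x$ and $\|P\|\le4$. The map $\Pi$ is a continuous selection of the subdifferential of the convex function $u\mapsto\sup_y\langle u,y\rangle-\frac12\|y\|^2-\gamma R(y)$. It is thus the gradient of that function, and $P$ is symmetric positive semi-definite. Also, $\frac34{\rm Id}\preceq G\preceq\frac54{\rm Id}$.

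By (a) and (A.2),

$$\|U(x,v)-\bar u\|\le\tfrac34\|x-x^-\|\le\sqrt m\,t.$$

Let $\sqrt m\,t\le\rho\le r/4$. If $\|y-x\|\le\rho$ and $\gamma\|w-v\|\le\rho$, then $\|U(y,w)-\bar u\|\le\frac{13}4\rho$. For such $y$ and $w$, the FB map is $T_w(y)=\Pi(U(y,w))$, and (**A.3**) yields

$$\|\partial_yT_w(y)-PG\|\le\frac{9\rho}r,\qquad\|\gamma^{-1}\partial_wT_w(y)-P\|\le\frac{4\rho}r,\qquad\|T_v(x)-x\|\le5\sqrt m\,t.\tag{A.3}$$

The matrix $PG$ is self-adjoint and positive semi-definite for the inner product $\langle G\cdot,\cdot\rangle$. Let $\nu$ be its largest eigenvalue.

**Lemma A.3.** *We have $\nu\le1-1/m$.*

**Proof.** Suppose not. Take a unit vector $e$ with $GPe=\nu e$. Then $\|Pe\|\geq\frac45\nu\geq\frac12$. For $g\sim\mathcal N(0,{\rm Id})$, consider the three events

$${\rm gain}(x,v+\eta g)\le\theta,\qquad\|g\|\le2\sqrt n,\qquad\big|\langle e,T_v(x)-x\rangle+t\langle Pe,g\rangle\big|\geq t/4.$$

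The first fails with probability at most $1/4$ by (b), and so does the second by Markov's inequality. The third fails with probability at most $1/\sqrt{2\pi}<0.4$, because $t\langle Pe,g\rangle$ has standard deviation at least $t/2$. Hence some $g$ satisfies all three.

Fix this $g$ and let $w=v+\eta g$. Let $z_0=x,z_1,\dots,z_m$ be the first iterates of the block for $\Phi_w$, and let $d_i=z_{i+1}-z_i$. By (A.2), $\sum_{i<m}\|d_i\|\le mt$. Also, $\gamma\|w-v\|\le2\sqrt n\,t\le mt$. We may therefore use (A.3) with $\rho=mt\le r/m^2$. The mean value inequality gives

$$d_0=T_v(x)-x+tPg+h_0,\qquad d_i=PGd_{i-1}+h_i\quad(1\le i<m),$$

with $\|h_0\|\le4t/m$ and $\|h_i\|\le9\|d_{i-1}\|/m^2$. In particular, $\sum_i\|h_i\|\le13t/m$.

Since $\langle e,PGd\rangle=\nu\langle e,d\rangle$ for all $d$, induction shows that for every $i<m$,

$$|\langle e,d_i\rangle|\geq\Big(1-\frac1m\Big)^i\,\frac t4-\frac{13t}m\geq\frac t{16}-\frac{13t}m\geq\frac t{32}.$$

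Thus $\sum_i\|d_i\|^2\geq2^{-10}mt^2$, which contradicts (A.2). □

**Proof of Theorem 2.1.** Let $\mathcal B=\{y:\|y-x\|_G\le r/(30m)\}$, which lies in $\mathbb B(x,r/(24m))$. Passing from the Euclidean norm to $\|\cdot\|_G$ multiplies operator norms by at most $\sqrt{5/3}<1.3$. Use (A.3) with $\rho=r/(24m)$, together with Lemma A.3. On $\mathcal B$, the Jacobian of $T_v$ has $G$-norm at most

$$1-\frac1m+\frac{1.3\cdot9}{24m}\le1-\frac1{2m}.$$

Moreover, $\|T_v(x)-x\|_G\le6rm^{-5/2}\le r/(120m^2)$. So $T_v$ is a contraction of $\mathcal B$ into itself. Its fixed point $x^\star$ satisfies

$$\|x^\star-x\|_G\le2m\|T_v(x)-x\|_G\le\frac r{60m}.$$

This proves (ii), and shows that $\mathbb B(x^\star,r/(70m))\subset\mathcal B$.

Let $y\in\mathcal B$. The FB iterates from $y$ converge to $x^\star$ with non-increasing values. Lower semi-continuity then gives $\Phi_v(T_v(y))\geq\Phi_v(x^\star)$. The contraction property gives $\|T_v(y)-y\|\geq\|y-x^\star\|/(2.6m)$. By Lemma A.2(i),

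$$\Phi_v(y)\geq\Phi_v(T_v(y))+\frac3{8\gamma}\|T_v(y)-y\|^2\geq\Phi_v(x^\star)+\frac{\|y-x^\star\|^2}{20\gamma m^2},$$

which is (i).

Finally, $x^\star$ and all the $y_k$ are values of the continuous map $\Pi$ on a ball. In the cases of (iii), the non-zero entries (singular values) of these values are at least $\sqrt{2\gamma\mu}$ in modulus. The support (rank) of $\Pi$ is therefore constant on the ball. □

# B Proof of Theorem 3.1

Let $\Gamma$ be the set of pairs $(x,\xi)\in(K\cap{\rm dom}(R))\times\mathbb R^n$ such that

$$\Phi(y)\geq\Phi(x)+\langle\xi,y-x\rangle-\tfrac12\|y-x\|_B^2\qquad\text{for all }y.\tag{B.1}$$

We may assume that $\Gamma\neq\emptyset$. Consider an MiFB sequence in $K$, and put

$$\ell_k=\|x_k-x_{k-1}\|,\qquad e_k=\frac3\gamma\Big(\sum_{i=0}^s\ell_{k-i}^2\Big)^{1/2},\qquad\tau=\frac{\gamma\vartheta}{18(s+1)}.$$

**Lemma B.1.** *For $k\geq1$, there are $\xi_k$ and $H_k$ with $(x_k,\xi_k)\in\Gamma$ and*

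$$\|\xi_k-v\|\le e_k,\qquad0\le H_k-\Phi_v(x_k)\le\tfrac\gamma{18}e_k^2,\qquad H_{k+1}\le H_k-\tau e_{k+1}^2.$$

**Proof.** We use the Lyapunov construction of [20]. Let

$$\xi_{k+1}=v+\gamma^{-1}(y_{a,k}-x_{k+1})+\nabla F(x_{k+1})-\nabla F(y_{b,k}).$$

The proximal inequality and (**A.2**) give (B.1) at $(x_{k+1},\xi_{k+1})$ for $B=(L+1/\gamma){\rm Id}$. If $\Phi+\frac12\|\cdot\|_B^2$ is convex, (B.1) also holds for that $B$, since a proximal subgradient of a convex function is a subgradient. Furthermore,

$$\gamma\|\xi_{k+1}-v\|\le2\ell_{k+1}+\textstyle\sum_i\omega_i\ell_{k-i}\le\gamma e_{k+1}.$$

Comparing $x_{k+1}$ with $x_k$ in the proximal problem gives

$$2\gamma\big(\Phi_v(x_{k+1})-\Phi_v(x_k)\big)\le-(1-\gamma L)\ell_{k+1}^2+2\ell_{k+1}\textstyle\sum_i\omega_i\ell_{k-i}.$$

Use $2\ell_{k+1}\ell_{k-i}\le\ell_{k+1}^2+\ell_{k-i}^2$. The claims follow with

$$H_k=\Phi_v(x_k)+\frac1{2\gamma}\sum_{i=0}^{s-1}A_i\ell_{k-i}^2,\qquad A_i=\sum_{j=i}^{s-1}\Big(\omega_j+\frac\vartheta{s+1}\Big)\le1.\qquad\square$$

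By (B.1), the set $\{(x,\xi+Bx):(x,\xi)\in\Gamma\}$ is monotone. The Debrunner–Flor extension theorem [6, Chapter 21] places it in the graph of a maximal monotone operator $\mathcal A$ with domain in $K$. Let $\lambda=\sigma/(nD)$ and $\Lambda=4B+\lambda{\rm Id}$. By Minty's theorem, the maps

$$x(z)=(\mathcal A+\Lambda-B)^{-1}z\in K,\qquad\xi(z)=z-\Lambda x(z)$$

are Lipschitz on $\mathbb R^n$. Each $(x,\xi)\in\Gamma$ equals $(x(z),\xi(z))$ for $z=\xi+\Lambda x$. Moreover,

$$\langle\xi(z)-\xi,\,x(z)-x\rangle\geq-\tfrac14\|x(z)-x\|_\Lambda^2\qquad\text{for all }z\text{ and all }(x,\xi)\in\Gamma.\tag{B.2}$$

**Lemma B.2.** *For $\rho>0$, there is a random variable $Z_\rho(v)$ with $\mathbb EZ_\rho\le3\det({\rm Id}+2DB/\sigma)$ such that the set*

$$V=\{\Phi_v(x):(x,\xi)\in\Gamma,\ \|\xi-v\|\le\rho\}$$

*is covered by at most $4Z_\rho(v)$ intervals of length $12\rho^2/\lambda$.*

**Proof.** Let $t^2=\rho^2/\lambda$. Let $q$ and $p$ be the densities of $\mathcal N(0,t^2\Lambda)$ and of $v$, and set $Z_\rho(v)=\int q(\xi(z)-v)\,dz$. Then

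$$\mathbb EZ_\rho=\int(q*p)\big(z-\Lambda x(z)\big)dz\le\int\sup_{x\in K}p(z-\Lambda x)\,dz\le\prod_{i=1}^n\Big(1+\frac{\Lambda_iD}{\sqrt{2\pi}\sigma}\Big).$$

Here the $\Lambda_i$ are the eigenvalues of $\Lambda$, and we enclosed $\Lambda K$ in a box with sides $\Lambda_iD$. The product is at most $3\det({\rm Id}+2DB/\sigma)$.

Take $(x,\xi)\in\Gamma$ with $\|\xi-v\|\le\rho$, so that $\|\xi-v\|_{\Lambda^{-1}}\le t$. For any $z$, put $d=x(z)-x$ and $b=\xi(z)-v$. Then $z-v-\Lambda x=b+\Lambda d$, and (B.2) gives

$$\|b+\Lambda d\|_{\Lambda^{-1}}^2\geq\|b\|_{\Lambda^{-1}}^2+\tfrac12\|d\|_\Lambda^2-2t\|d\|_\Lambda\geq\|b\|_{\Lambda^{-1}}^2-2t^2.$$

Hence

$$q(z-v-\Lambda x)\le3\,q(\xi(z)-v)\qquad\text{for all }z.\tag{B.3}$$

Now let $x^1,\dots,x^k$ be such points, with values of $\Phi_v$ increasing by at least $6t^2$ at each step. By (B.1), the distance $\varsigma=\|x^i-x^j\|_\Lambda$ satisfies

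$$6t^2|i-j|\le t\varsigma+\varsigma^2/8\le2t^2+\varsigma^2/4.$$

So $\varsigma^2\geq16t^2|i-j|$. Consider the Gaussian densities $q_i=q(\cdot-v-\Lambda x^i)$. Under $q_i$, the event $q_j\geq q_i$ has probability at most $\frac12\exp(-2|i-j|)$. These bounds sum to less than $1/6$ over $j\neq i$. Therefore $\int\max_iq_i\geq5k/6$, and (B.3) gives $k\le4Z_\rho(v)$. A maximal $6t^2$-separated subset of $V$ provides the cover. □

**Proof of Theorem 3.1.** (ii) Consider the indices $k$ with $e_k\in\,]\rho/2,\rho]$. By Lemmas B.1 and B.2, their values $H_k$ lie in at most $4Z_\rho$ intervals of length $(12/\lambda+\gamma/18)\rho^2$. These values differ pairwise by at least $\tau\rho^2/4$. The number of such indices is thus at most

$$C\,\frac{s+1}\vartheta\Big(1+\frac1{\gamma\lambda}\Big)Z_\rho(v).$$

A step longer than $\epsilon$ has $3\epsilon/\gamma<e_k\le3\sqrt{s+1}\,D/\gamma$. Summing over dyadic values of $\rho$ in this range defines $M$ and proves (3.2).

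(i) It suffices to treat $B=(L+1/\gamma){\rm Id}$ and each ball $K$ of integer radius. A Lipschitz map of $\mathbb R^n$ is differentiable almost everywhere, sends null sets to null sets, and has a null set of critical values [12, Chapter 3]. So for almost every $v$, the map $\xi(\cdot)$ has an invertible derivative at every point of $\mathcal Z=\xi^{-1}(v)$.

Since $\xi(z)-z$ is bounded, $\mathcal Z$ is compact, and hence finite. It is non-empty, because Lemma B.1 gives $e_k\to0$ and thus $\xi_k\to v$. Differentiability near $\mathcal Z$, and compactness elsewhere, give a constant $C_v$ with

$${\rm dist}(z,\mathcal Z)\le C_v\|\xi(z)-v\|\qquad\text{for all }z.$$

Apply this at $z=\xi_k+\Lambda x_k$. It shows that $x_k$ is within $O(e_k)$ of the finite set $x(\mathcal Z)$. As $\ell_k\to0$, the sequence converges to one point $x^\star$ of this set, and $\|x_k-x^\star\|=O(e_k)$.

Passing to the limit in (B.1) and using lower semi-continuity, we get $(x^\star,v)\in\Gamma$ and $\Phi(x_k)\to\Phi(x^\star)$. In particular, $x^\star$ is critical for $\Phi_v$. Finally, (B.1) with $y=x^\star$ gives

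$$0\le H_k-\Phi_v(x^\star)=O(e_k^2)=O(H_{k-1}-H_k).$$

Thus $H_k-\Phi_v(x^\star)$ decays geometrically, and so do $e_k$ and $\|x_k-x^\star\|$. □

# C Proof of Theorem 3.3

Let $k=n-2$ and $c=1/100$. Write $x=(t,z,y)\in\mathbb R\times\mathbb R\times\mathbb R^k$ and $v=(v_t,v_z,v_y)$. Identify a word $b\in\{\pm1\}^j$ with $(b,0,\dots,0)\in\mathbb R^k$, and put $\beta(y)=c\sum_i2^{-i}y_i$.

The domain of $R$ is divided into levels. Level $l$ lies in the hyperplane $t=4l$ and consists of the following pairs $(z,y)$.

| Level | Pairs $(z,y)$ |
|---|---|
| $3j$, for $0\le j\le k$ | $(0,b)$ with $b\in\{\pm1\}^j$ |
| $3j+1$, for $0\le j<k$ | $(\pm1,b)$ with $b\in\{\pm1\}^j$ |
| $3j+2$, for $0\le j<k$ | $(b_{j+1},b)$ with $b\in\{\pm1\}^{j+1}$ |
| $3k+1$ | $(z,b)$ with $z\in\mathbb R$ and $b\in\{\pm1\}^k$ |

On this domain let $R=-4t+\beta(y)z$. On the last level, add the term $\psi(z)-2^{1-k}cz$, where $\psi(0)=\psi'(0)=0$ and $\psi''(z)=\min\{1,\max\{0,|z|-1\}\}$.

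**The assumptions** The function $R$ is semi-algebraic, lsc and bounded from below. Since $\psi$ grows quadratically, (**A.4**) holds with $\Delta=O(n)$. The domain consists of points and lines at mutual distance at least $1$. By Lemma A.2(ii), on each ball of radius $1/5$ in (**A.3**)(b), the proximity operator takes its values in a single piece. There it is constant, or it is a one-dimensional proximity operator with the $1$-Lipschitz derivative $1/(1+\psi'')$. So (**A.3**) holds with $r=1/5$.

**The trajectory** By Chebyshev's inequality, $\|v\|_\infty\le c$ with probability at least $1-1/(4n)$. Assume this. From a point $(t,z,y)$ of the domain with $|z|\le1$, the FB step minimizes

$$\tfrac12(t'-t-4-v_t)^2+\Big[\tfrac12\|y'-y\|^2-\langle v_y,y'-y\rangle\Big]+\Big[\tfrac12(z'-z)^2+(\beta(y')-v_z)z'\Big],$$

with the additional term in the second bracket on the last level. As $y'-y$ is an integer vector, the first bracket lies between $0.49\|y'-y\|^2$ and $0.51\|y'-y\|^2$. The second bracket is at least $-4c$. It is within $3c$ of $\frac12(z'-z)^2$ when $|z'|\le1$.

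Before the last level, some move to the next level costs less than $1.1$, while every other level costs more than $7.8$. On the last level, staying costs less than $8.1$ and going back costs more than $31$. So the trajectory advances one level per step, and then remains on the last level. Changing a recorded sign $b_i$ costs at least $1.96$, so it never happens.

From level $3j$, the step chooses $z'={\rm sign}(v_z-\beta(b))$. The next step keeps this value and records it as $b_{j+1}$. The third step resets $z$ to $0$. This is a bisection, so $|v_z-\beta(b)|\le2^{-k}c$ on level $3k$.

From then on, each step increases $z$ by

$$v_z-\beta(b)+2^{1-k}c\in[2^{-k}c,\;3\cdot2^{-k}c],$$

as long as $z$ stays at most $1$. This lasts for more than $2^k$ steps. All earlier steps have length at least $4$, and $2^{-k}c=2^{-n}/25$. □
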